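\documentclass[10pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Ho}{\mathcal{H}}
\newcommand{\cx}[1]{[\![#1]\!]}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sq}{Sq}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[lemma]{Remark}
\newtheorem{definition}[lemma]{Definition}

\begin{document}
\parindent0em
\setlength\parskip{.1cm}
\title{Khovanov cohomology does not determine the $s$-invariant}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct knots with isomorphic integral Khovanov cohomology, reduced and unreduced, such that one of them is slice while the other has arbitrarily large Rasmussen invariant over every field. Given $N$, the knots can be chosen so that their Bar-Natan complexes are homotopy equivalent modulo $H^N$. Hence no fixed page of the associated spectral sequence determines the $s$-invariant either.
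\end{abstract}

\maketitle

\section{Introduction}

Rasmussen's bound $|s(K)|\leq 2g_\ast(K)$ for the smooth slice genus \cite{Ras} comes from Lee's deformation \cite{Lee} of the Khovanov complex \cite{Kho}. In calculations, however, $s(K)$ is often extracted from the Khovanov cohomology groups alone. This always works for knots satisfying the Knight Move Conjecture, see \cite[\S 5.1]{Ras}, and a refined version of the method was used in \cite{FGMW} to test potential counterexamples to the smooth Poincar\'e conjecture. The Knight Move Conjecture is false \cite{MM}, and the Poincar\'e polynomial may appear to allow several values of $s(K)$. The algorithm of Sch\"utz \cite{Sch} avoids this difficulty by working with the deformed complex throughout.

This leaves the question whether the deformation is really needed, or whether $s(K)$ is some function of the Khovanov cohomology of $K$. There are many known pairs of knots with the same Khovanov cohomology, obtained by mutation or by twisting bands \cite{Wat}. But mutation preserves the $s$-invariant \cite{KWZ}, and to our knowledge no pair with different $s$-invariants was known.

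We show that such pairs exist. For every $N$ we construct two knots whose Bar-Natan complexes are homotopy equivalent over $\Z[H]/(H^N)$, and whose $s$-invariants differ by $2$ over every field, see Theorem \ref{thm:main}. In particular their Khovanov cohomology groups agree in every bidegree and with any coefficients. Taking connected sums gives a slice knot that shares its Khovanov cohomology with a knot of arbitrarily large $s$-invariant, see Corollary \ref{cor:slice}.

The proof does not calculate the cohomology. Its main ingredient is a splitting result for certain Brunnian tangles: modulo $H^N$, their complex is the direct sum of the identity tangle and a complex on which twisting acts by a grading shift. Such a tangle can nevertheless change the $s$-invariant by an arbitrary amount. We start from a connected sum that is symmetric in two crossings, and insert one of these tangles so that it cancels the contribution of one summand to $s$. This destroys the symmetry for $s$, but keeps it modulo $H^N$.

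Summands of Khovanov cohomology which are shifted by twisting a band appear in the work of Hedden--Watson \cite{HW} and Wang \cite{Wan}, and complexes annihilated by turnbacks are familiar from \cite{CK,Roz}. Our lower bound for $s$ is an instance of the argument of Kawamura \cite{Kaw} and Lobb \cite{Lob}. The Dehornoy order was used by Ito \cite{Ito} to find large elements in normal subgroups of braid groups, and we use it for a similar purpose.

\section{Bar-Natan cohomology of tangles}\label{sec:background}

An \emph{$n$-tangle} has $n$ endpoints at the top and $n$ at the bottom. We write $YZ$ for $Y$ placed above $Z$, and $Y\sqcup Z$ for $Y$ placed to the left of $Z$. The identity tangle is $1_n$, or simply $1$. The braid generators are $\sigma_i$, and $e_i$ is the other crossingless tangle on the strands $i,i+1$, consisting of an upper and a lower arc. For $n=2$ we omit the index. We write $\tr_L^m Z$ and $\tr_R^m Z$ for the result of closing the $m$ leftmost or rightmost strands of $Z$, and $\widehat{Z}$ for the full closure. Knots are identified with $1$-tangles, so that composition is connected sum.

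A \emph{string link} is a tangle without closed components which joins the $i$-th upper endpoint to the $i$-th lower endpoint for all $i$. Braids and string links are oriented downwards, and $\sigma_i$ is a positive crossing. If $\overline{Z}$ denotes the reflection of a string link $Z$ in a horizontal plane, then $Z\overline{Z}$ is concordant to the identity.

We use the category of dotted cobordisms over $\Z[H]$, see \cite{BN,Kho2} and \cite[\S 2]{Sch}. A sphere evaluates to $0$ and a dotted sphere to $1$, a dot $x$ satisfies $x^2=Hx$, and a tube can be cut at the cost of the factor $x+x'-H$, where $x,x'$ are dots on its two sides. Births and deaths have quantum degree $1$, saddles have degree $-1$, and dots and $H$ have degree $-2$. An oriented tangle $Z$ has a complex $\cx{Z}$, whose homotopy type is an isotopy invariant. It is built from
\begin{equation}\label{eq:crossing}
\cx{\sigma}=\bigl(1\{1\}\stackrel{\mu}{\longrightarrow}e\{2\}\bigr),\qquad
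\cx{\sigma^{-1}}=\bigl(e\{-2\}\stackrel{\Delta}{\longrightarrow}1\{-1\}\bigr),
\end{equation}
where $\mu$ and $\Delta$ are the saddles and $1$ sits in homological degree $0$. All homotopy equivalences preserve both gradings. Working \emph{modulo $H^N$} means that we tensor the morphism sets with $\Z[H]/(H^N)$.

We need three elementary facts.
\begin{enumerate}
\item[(B1)] The degree $0$ endomorphisms of a crossingless tangle without closed components are the integer multiples of the identity. The same holds modulo $H^N$.
\item[(B2)] If $\ell$ and $\rho$ are dots on the left and right strand of $1_2$, then
\[
\mu(\ell-\rho)=0,\qquad(\ell-\rho)\Delta=0,\qquad\Delta\mu=\ell+\rho-H.
\]
If $x$ and $x'$ are dots on the two arcs of $e$, then $\mu\Delta=x+x'-H$.
\item[(B3)] If $x$ and $x'$ are dots on the same strand on opposite sides of a crossing, then $x\simeq H-x'$. By (B2), the reversed saddle at the crossing is a homotopy.
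\end{enumerate}

For a knot $K$, closing up $\cx{K}$ gives the unreduced Bar-Natan complex, and setting the dot at the endpoint to $0$ instead gives the reduced one. Setting $H=0$ recovers the corresponding Khovanov complexes.

Let $\F$ be a field. The reduced Bar-Natan cohomology $\Ho^\ast(K)$ over $\F[H]$ has rank one, and $s^\F(K)\in 2\Z$ is the largest quantum degree of a non-torsion class in $\Ho^0(K)$, see \cite{KWZ} and compare \cite{MTV,LS}. We usually write $s$ for $s^\F$. It is a concordance homomorphism, and
\begin{equation}\label{eq:genus}
|s(K)-s(K')|\leq 2g
\end{equation}
if there is a connected cobordism of genus $g$ between $K$ and $K'$. If a braid $b\in B_n$ of exponent sum $w(b)$ closes to a knot, then \cite{Pla,Shu}
\begin{equation}\label{eq:bennequin}
s(\widehat{b})\geq w(b)-n+1.
\end{equation}
The usual proof uses only \eqref{eq:genus} and the value of $s$ on positive knots, so it works over every field.

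\section{The construction}\label{sec:construction}

We group the first $2r$ strands of a tangle into $r$ adjacent pairs.

\begin{definition}
Let $r\geq 3$ and $n>2r$. A string link $Z$ on $n$ strands is \emph{$r$-Brunnian} if $e_{2j-1}Z$ and $Ze_{2j-1}$ are both isotopic to $e_{2j-1}$, for $j=1,\ldots,r$.
\end{definition}

Any two strands of such a $Z$ avoid one of the $r$ pairs, so all linking numbers of $Z$ vanish. Reversing a strand therefore changes neither the number of positive nor the number of negative crossings. It follows that
\begin{equation}\label{eq:absorb}
e_{2j-1}\cx{Z}\simeq e_{2j-1}\simeq\cx{Z}e_{2j-1}\qquad(j=1,\ldots,r)
\end{equation}
without any shift of gradings.

\begin{proposition}\label{prop:large}
For $d\geq 3$ and $M\geq 1$ there is a $d$-Brunnian string link $X$ on $n=2d+1$ strands such that
\[
s^\F(\widehat{Xb})\geq 2M+w(b)-n+1
\]
for every field $\F$ and every $b\in B_n$ for which $\widehat{Xb}$ is a knot.
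\end{proposition}

Next we describe how to close up pairs of strands. For $v\in\{+1,-1,0,\infty\}^r$ let
\[
\tau_v=\sigma_1^{v_1}\sigma_3^{v_2}\cdots\sigma_{2r-1}^{v_r},\qquad\lambda_r=\sigma_2\sigma_4\cdots\sigma_{2r},
\]
where $\sigma_i^\infty$ stands for $e_i$. For an $n$-tangle $Z$ with $n>2r$ define the $(n-2r)$-tangles
\[
Z[v]=\tr_L^{2r}(Z\tau_v\lambda_r),\qquad [v]Z=\tr_L^{2r}(\lambda_r\tau_vZ).
\]
Closing the strands one at a time, we see that first Reidemeister moves turn $1_n[v]$ and $[v]1_n$ into $1_{n-2r}$, together with one split circle for each entry $v_j=0$.

From now on $N\geq 2$ is an even integer, and $\varepsilon$ is the sequence of $N$ entries $+1$ followed by $N$ entries $-1$.

\begin{proposition}\label{prop:split}
Let $Z$ be a $2N$-Brunnian string link. Modulo $H^N$ there are chain maps $i\colon 1\to\cx{Z[\varepsilon]}$ and $p\colon\cx{Z[\varepsilon]}\to 1$ of bidegree $(0,0)$ with $p\circ i\simeq\id$.
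\end{proposition}

Our knots are obtained in four steps. Put
\[
c=4N+2,\qquad k=2c+1,\qquad d=2N+1+k,
\]
and let $\delta$ be the sequence of $c$ entries $+1$ followed by $c$ entries $-1$.

{\bf Step 1.} Let $X$ be given by Proposition \ref{prop:large}, for a value of $M$ to be fixed in Step 3.

{\bf Step 2.} Form the string links
\[
V=[\varepsilon,+1]X,\qquad U=\overline{X}[\varepsilon],
\]
which have $2k+1$ and $2k+3$ strands, respectively. As $X$ and $\overline{X}$ are $d$-Brunnian, we have isotopies
\begin{equation}\label{eq:cuts}
Ve_{2j-1}\cong e_{2j-1},\qquad Ue_{2j+1}\cong e_{2j+1}\quad(j=1,\ldots,k),\qquad e_1U\cong e_1.
\end{equation}
Indeed, in each case the factor $e$ can be placed directly next to $X$ or $\overline{X}$. By \eqref{eq:absorb} the corresponding homotopy equivalences involve no shift.

{\bf Step 3.} Let $T=\tr_R^{2k-1}(\tau_{(0,\delta)}\lambda_kV)$, a string link on two strands, and for odd $m$ let $A_m$ be the knot $\widehat{T\sigma^m}$. Then $A_{\pm1}=V[\pm1,\delta]$, and $\widehat{Te}=V[\infty,\delta]$ is the unknot by \eqref{eq:cuts}.

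The knot $A_{-3}$ has the form $\widehat{Xb}$ for a braid $b$ that does not depend on $M$. We can therefore fix $M$ so large that $s^\F(A_{-3})>0$ for all fields $\F$.

{\bf Step 4.} For a $2$-tangle $Y$ and $\eta\in\{+1,-1,\infty\}^k$ let
\[
L(Y;\eta)=\bigl((Y\sqcup V)\,U\bigr)[0,\eta].
\]
For $\alpha,\beta\in\{\pm1\}$ define the knot
\[
K_{\alpha,\beta}=L(T\sigma^\beta;\alpha,\delta).
\]

If $U$ is replaced by the identity, the crossing $\sigma_2$ of $\lambda_{k+1}$ becomes nugatory and $K_{\alpha,\beta}$ turns into $A_\beta\#A_\alpha$. The next two propositions say that $U$ preserves the symmetry of this connected sum modulo $H^N$, but removes the contribution of $A_\alpha$ to the $s$-invariant.

\begin{proposition}\label{prop:same}
Modulo $H^N$ we have $\cx{K_{+1,-1}}\simeq\cx{K_{-1,+1}}$.
\end{proposition}

\begin{proposition}\label{prop:different}
Over every field, $s(K_{\alpha,\beta})=s(A_\beta)$ and $s(A_1)=s(A_{-1})+2$.
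\end{proposition}

The four propositions are proved in Section \ref{sec:proofs}. Taking $K=K_{+1,-1}$ and $K'=K_{-1,+1}$, and increasing $N$ if it is odd, we obtain our main result.

\begin{theorem}\label{thm:main}
For every $N\geq 1$ there are knots $K$ and $K'$ such that $\cx{K}$ and $\cx{K'}$ are homotopy equivalent modulo $H^N$, while
\[
s^\F(K')=s^\F(K)+2
\]
for every field $\F$. In particular, the Khovanov complexes of $K$ and $K'$, reduced or unreduced, are homotopy equivalent as bigraded complexes over $\Z$.
\end{theorem}

\section{Proofs}\label{sec:proofs}

We begin with the existence of $X$. Call a word in the generators of $B_m$ \emph{negative} if it contains $\sigma_{m-1}^{-1}$ but not $\sigma_{m-1}$. By a theorem of Dehornoy \cite{Deh}, if $u\in B_m$ does not lie in $B_{m-1}$, then $u$ or $u^{-1}$ is represented by a negative word.

\begin{proof}[Proof of Proposition \ref{prop:large}]
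The pure braids in $B_{d+2}$ that become trivial when any one strand is deleted form a normal subgroup $G$. It is non-trivial, as it contains the iterated commutator of the $d+1$ standard generators of the free group obtained by moving the last strand around the others. A non-trivial element of $G$ does not lie in $B_{d+1}$. So $G$ contains an element
\[
u=u_1\sigma_{d+1}^{-1}u_2,
\]
where the words $u_1,u_2$ do not contain $\sigma_{d+1}$. Then $y=u_2u^2u_2^{-1}$ lies in $G$, and
\[
y\,\sigma_{d+1}=u_2u_1\sigma_{d+1}^{-1}u_2u_1
\]
is a negative word.

Let $W\in B_{n+1}$ be obtained from $y$ by doubling each of the first $d$ strands. An arc joining the two strands of a doubled pair at one end can be pulled through $W$ to the other end. This deletes a strand of $y$, so $W$ is $d$-Brunnian. In particular $w(W)=0$. Cabling the word above shows that $W\sigma_n$ is represented by a negative word. This word has exponent sum $1$, and contains $\sigma_n^{-1}$ some number $m\geq1$ of times.

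Define $X=\bigl(\tr_R^1(W\sigma_n)\bigr)^M$. Since $\sigma_n$ commutes with $e_1,e_3,\ldots,e_{2d-1}$ and $\tr_R^1(\sigma_n)\cong 1$, this string link is $d$-Brunnian.

In each of the $M$ factors, delete all but one of the letters $\sigma_n^{-1}$, using $m-1$ saddles. The remaining letter disappears by a first Reidemeister move, and leaves an $n$-braid of exponent sum $m+1$. Thus $M(m-1)$ saddles turn $\widehat{Xb}$ into the closure of an $n$-braid of exponent sum $M(m+1)+w(b)$. Using $t$ further saddles, for some $t\geq0$, add positive letters until the closure is a knot. Now \eqref{eq:genus} and \eqref{eq:bennequin} give
\[
s(\widehat{Xb})\geq\bigl(M(m+1)+w(b)+t-n+1\bigr)-\bigl(M(m-1)+t\bigr),
\]
which is the claim.
\end{proof}

For the splitting we first write down explicit maps for the trivial string link. We then observe that modulo $H^N$ they factor through resolutions in which $Z$ can be removed.

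\begin{proof}[Proof of Proposition \ref{prop:split}]
Let $r=2N$, $P=\{1,\ldots,N\}$ and $Q=\{N+1,\ldots,r\}$. For $S\subset\{1,\ldots,r\}$ put
\[
e_S=\prod_{j\in S}e_{2j-1},\qquad C_S=\tr_L^{2r}\bigl(\cx{Z}\,e_S\,\cx{\lambda_r}\bigr).
\]
Let $C^0_S$ be the same complex with $Z$ replaced by the identity. For $j\notin S$ the saddles on the $j$-th pair give chain maps $\mu_j\colon C_S\to C_{S\cup\{j\}}$ and $\Delta_j\colon C_{S\cup\{j\}}\to C_S$, and we use the same letters for the complexes $C_S^0$. Saddles with different indices commute.

By \eqref{eq:crossing}, $\cx{Z[\varepsilon]}$ is the total complex of a cube whose vertices are shifts of the $C_S$. Its edges are the $\mu_j$ with $j\in P$ and the $\Delta_j$ with $j\in Q$. The vertex $C_\emptyset$ is not shifted.

\emph{Comparison with the trivial string link.} By \eqref{eq:absorb} there are homotopy equivalences $\varphi_j\colon\cx{Z}e_{2j-1}\to e_{2j-1}$. For $j,j'\in S$, the two equivalences $\cx{Z}e_S\to e_S$ induced by $\varphi_j$ and $\varphi_{j'}$ agree up to homotopy and sign, by (B1). This sign does not change when $S$ is enlarged. Choose the signs of the $\varphi_j$ so that they all agree for $S=\{1,\ldots,r\}$. They then agree for every $S$.

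We obtain homotopy equivalences $\varphi_S\colon C_S\to C_S^0$ for $S\neq\emptyset$, and write $\varphi_j$ for $\varphi_{\{j\}}$. They commute up to homotopy with every saddle between two non-empty subsets, because both equivalences can be induced from an index in the smaller subset.

The map $\varphi_j$ also commutes up to homotopy with $\mu_j\Delta_j$. By (B2) it suffices to check this for dots on the two arcs of $e_{2j-1}$. The lower arc contains an endpoint of $Ze_{2j-1}$. A dot on the upper arc is homotopic to a dot at an upper endpoint by (B3), since each strand of a string link passes through crossings an even number of times. Dots at endpoints commute with all morphisms. Altogether we get
\begin{equation}\label{eq:compare}
\varphi_{j'}\,\mu_{j'}\Delta_j\,\varphi_j^{-1}\simeq\mu_{j'}\Delta_j\colon C^0_{\{j\}}\to C^0_{\{j'\}}\qquad\text{for all }j,j'.
\end{equation}

First Reidemeister moves show that $C_S^0$ is homotopy equivalent to the identity tangle together with some circles. Hence
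\begin{equation}\label{eq:vanish}
\text{$\Hom(1,C_S)$ and $\Hom(C_S,1)$ have cohomology only in degree $0$ if $S\neq\emptyset$.}
\end{equation}
They are in fact homotopy equivalent to free modules, so \eqref{eq:vanish} remains true modulo $H^N$.

\emph{The maps for the trivial string link.} The complex $C^0_\emptyset$ is equivalent to the identity tangle together with $r$ circles, the $j$-th of which contains the left strand of the $j$-th pair. Let $\iota\colon 1\to C^0_\emptyset$ and $\pi\colon C_\emptyset^0\to1$ be given by the births and deaths of these circles. Let $x_j$ be a dot on the left strand of the $j$-th pair, and $x_{r+1}$ a dot at the first lower endpoint. By (B3), applied to the crossing $\sigma_{2j}$, a dot on the right strand of the $j$-th pair is homotopic to $H-x_{j+1}$. Put
\[
a_j=x_j+x_{j+1}-H,\qquad b_j=x_j-x_{j+1}.
\]
On $C^0_\emptyset$, (B2) now reads
\[
\mu_ja_j\simeq0,\qquad a_j\Delta_j\simeq0,\qquad\Delta_j\mu_j\simeq b_j.
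\]

Consider the ring $\Z[H][x_1,\ldots,x_{r+1}]/(x_j^2-Hx_j)$. Modulo the $b_j$ with $j\in P$, each $a_j$ with $j\in P$ equals $2x_1-H$. As $(2x_1-H)^2=H^2$ and $N$ is even, their product equals $H^N$. The same argument applies to $Q$. So there are homogeneous elements $f_j$ of this ring with
\[
\sum_{j\in P}b_jf_j=\prod_{j\in P}a_j-H^N,\qquad\sum_{j\in Q}b_jf_j=\prod_{j\in Q}a_j-H^N.
\]
Furthermore,
\begin{equation}\label{eq:unit}
\pi\,a_1\cdots a_r\,\iota\simeq\id.
\end{equation}
To see this, expand the product. A monomial contributes only if it contains all of $x_1,\ldots,x_r$. This forces us to take $x_1$ from $a_1$, then $x_2$ from $a_2$, and so on.

\emph{The maps for $Z$.} Define chain maps of bidegree $(0,0)$ by
\begin{align*}
\xi&=\sum_{j\in P}\Delta_j\,\varphi_j^{-1}\,\mu_j\,f_j\,\iota\colon 1\to C_\emptyset,\\
\zeta&=\sum_{j\in Q}\pi\,f_j\,\Delta_j\,\varphi_j\,\mu_j\colon C_\emptyset\to1.
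\end{align*}
By \eqref{eq:compare}, the compositions $\varphi_j\mu_j\xi$, $\zeta\Delta_j\varphi_j^{-1}$ and $\zeta\xi$ can be calculated as if $Z$ were trivial. In that case $\xi$ and $\zeta$ are homotopic to $(\prod_{P}a_j-H^N)\iota$ and $\pi(\prod_Qa_j-H^N)$, respectively. Using \eqref{eq:unit} for the last statement, we find that modulo $H^N$
\begin{equation}\label{eq:modrel}
\mu_j\xi\simeq0\quad(j\in P),\qquad\zeta\Delta_j\simeq0\quad(j\in Q),\qquad\zeta\xi\simeq\id.
\end{equation}

For the rest of the proof we work modulo $H^N$. The vertices with $S\subset P$ form a subcomplex $C^+$ of $\cx{Z[\varepsilon]}$, and those with $S\subset Q$ form a quotient complex $C^-$. We extend $\xi=\xi_\emptyset$ to a chain map $1\to C^+$, constructing components $\xi_S\colon1\to C_S$ of homological degree $-|S|$ by induction on $|S|$. The coboundary of $\xi_S$ has to be the cocycle
\[
\sum_{j\in S}\pm\,\mu_j\,\xi_{S\setminus\{j\}}\in\Hom^{1-|S|}(1,C_S).
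\]
This cocycle is a coboundary, by \eqref{eq:modrel} if $|S|=1$ and by \eqref{eq:vanish} if $|S|\geq2$. In the same way $\zeta$ extends to a chain map $C^-\to1$.

Let $i$ and $p$ be the resulting maps to and from $\cx{Z[\varepsilon]}$. The only vertex common to $C^+$ and $C^-$ is $C_\emptyset$, so $p\circ i=\zeta\xi\simeq\id$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:same}]
We work modulo $H^N$. Apply Proposition \ref{prop:split} to $Z=\overline{X}$, and let $J$ be the mapping cone of $i\colon1\to\cx{U}$. Since $i$ has a left homotopy inverse,
\[
\cx{U}\simeq1\oplus J.
\]
By \eqref{eq:cuts} we have $e_1\cx{U}\simeq e_1$. Under this equivalence, the map $e_1\to e_1\cx{U}$ induced by $i$ becomes a degree $0$ endomorphism of $e_1$ with a left inverse. By (B1) it is $\pm\id$, so $e_1J$ is contractible. The same argument shows that $Je_3$ is contractible. Now \eqref{eq:crossing} gives
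\[
\cx{\sigma_1^\beta}\,J\,\cx{\sigma_3^\alpha}\simeq J\{\alpha+\beta\}.
\]

The diagram of $K_{\alpha,\beta}$ consists of the tangle $\sigma_1^\beta U\sigma_3^\alpha$ and a remainder that does not depend on $\alpha$ or $\beta$. Let $D$ be the complex obtained by gluing $J$ to the complex of this remainder. Then
\[
\cx{K_{\alpha,\beta}}\simeq\cx{A_\beta\#A_\alpha}\oplus D\{\alpha+\beta\}.
\]
The homotopy type of the right-hand side does not change if $\alpha$ and $\beta$ are exchanged.
\end{proof}

To calculate the $s$-invariants we need to know when a crossing change has an effect. The following lemma is in the spirit of Van Cott's results on cables \cite{VC}.

\begin{lemma}\label{lem:step}
Let $K_+$ and $K_-$ be knots whose diagrams differ in one crossing, which is positive in $K_+$. If the unoriented resolution of this crossing is the unknot, then
\[
s(K_+)=s(K_-)+2\qquad\text{or}\qquad s(K_+)=s(K_-)=0.
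\]
\end{lemma}

\begin{proof}
The oriented resolution is a link with two components. Let $l$ be their linking number. Let $C_0$ and $C_\infty$ be the reduced complexes over $\F[H]$ of the oriented and the unoriented resolution, where the remaining crossings keep the signs they have in $K_\pm$. Orienting the unknot requires reversing one of the two components. Hence $C_\infty$ is equivalent to a single copy of $\F[H]$ in homological degree $2l$, and if $l=0$ its generator has quantum degree $0$.

Write $\Ho_0$ and $\Ho_\infty$ for the cohomology of $C_0$ and $C_\infty$ in homological degree $0$. As $C_\infty$ has no cohomology in odd degrees, the long exact sequences coming from \eqref{eq:crossing} give
\begin{align*}
\Ho^0(K_+)&=\ker\bigl(\mu\colon\Ho_0\{1\}\to\Ho_\infty\{2\}\bigr),\\
\Ho^0(K_-)&=\operatorname{coker}\bigl(\Delta\colon\Ho_\infty\{-2\}\to\Ho_0\{-1\}\bigr).
\end{align*}
The two arcs of $e$ are joined by a component of the oriented resolution, which passes through crossings an even number of times. So $\mu\Delta=\pm H$ on $\Ho_\infty$, by (B2) and (B3). The cokernel of the natural map $\Ho^0(K_+)\{-2\}\to\Ho^0(K_-)$ is therefore
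\[
\Ho_0\{-1\}/(\ker\mu+\im\Delta)\cong\im\mu/\im\mu\Delta\subset\Ho_\infty/H\Ho_\infty,
\]
and this is concentrated in quantum degree $0$.

If $s(K_-)\neq0$, a non-torsion class of degree $s(K_-)$ lies in the image of the natural map. Thus $s(K_+)\geq s(K_-)+2$. Equality holds by \eqref{eq:genus}, since a crossing change gives a cobordism of genus one. If $s(K_+)\neq0$, apply the same argument to the mirrors.
\end{proof}

The next lemma expresses that $X$ and $\overline{X}$ cancel once $T$ is removed from $K_{\alpha,\beta}$.

\begin{lemma}\label{lem:zero}
For $\alpha,\gamma\in\{\pm1\}$ we have $s\bigl(L(\sigma^\gamma;\alpha,\delta)\bigr)=0$.
\end{lemma}

\begin{proof}
We first show that $L(\sigma^\gamma;\eta)$ has slice genus at most $c$ for every $\eta\in\{\pm1\}^k$. Take the oriented resolution of the crossing $\sigma^\gamma$, of the $4N+2$ crossings added to $X$ in forming $V$, and of the $4N$ crossings added to $\overline{X}$ in forming $U$. These $8N+3$ saddles turn $(\sigma^\gamma\sqcup V)U$ into
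\[
\bigl(1_2\sqcup\tr_L^{4N+2}X\bigr)\,\tr_L^{4N}\overline{X}.
\]
In general, one oriented saddle relates $1_1\sqcup\tr_L^1Z$ to $Z$, and one relates $(\tr_L^1Z)(\tr_L^1Z')$ to $\tr_L^1(ZZ')$. So $2+4N$ further saddles lead to $\tr_L^{4N}(X\overline{X})$, which is concordant to the identity together with $4N$ circles.

Applying $[0,\eta]$ to the latter and closing up gives an unlink with $4N+2$ components, which we cap off with discs. The result is a connected oriented surface bounding $L(\sigma^\gamma;\eta)$, of Euler characteristic $(4N+2)-(12N+5)=1-2c$. Hence
\begin{equation}\label{eq:bounded}
\bigl|s\bigl(L(\sigma^\gamma;\eta)\bigr)\bigr|\leq2c\qquad\text{for all }\eta\in\{\pm1\}^k.
\end{equation}

If one entry of $\eta$ is replaced by $\infty$, then \eqref{eq:cuts} allows us to remove first $U$ and then $V$, and we obtain the unknot. So Lemma \ref{lem:step} applies to changing the sign of any entry of $\eta$.

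Suppose that $s\bigl(L(\sigma^\gamma;\alpha,\delta)\bigr)>0$. Change the $c$ negative entries of $\delta$ to $+1$, one at a time. Each change raises $s$ by $2$, and we end with a value greater than $2c$. This contradicts \eqref{eq:bounded}. If the $s$-invariant is negative, changing the $c$ positive entries gives a contradiction in the same way.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:different}]
The knots $A_m$ and $A_{m+2}$ differ by a crossing change whose unoriented resolution is the unknot $\widehat{Te}$. Since $s(A_{-3})>0$, Lemma \ref{lem:step} gives
\begin{equation}\label{eq:linear}
s(A_{m+2})=s(A_m)+2\qquad\text{for }m=-3,-1,1.
\end{equation}
This includes the second claim.

For the first claim let $\gamma\in\{\pm1\}$, and write the tangle $T\sigma^\beta$ in $K_{\alpha,\beta}$ as $(T\sigma^{\beta-\gamma})\,\sigma^\gamma$. One saddle adds a crossing and turns the first factor into $T\sigma^{\beta-2\gamma}$. A second saddle turns it into $1_1\sqcup\tr_L^1(T\sigma^{\beta-2\gamma})$, which is the identity with the knot $A_{\beta-2\gamma}$ tied into one strand. This is a cobordism of genus one from $K_{\alpha,\beta}$ to
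\[
A_{\beta-2\gamma}\,\#\,L(\sigma^\gamma;\alpha,\delta).
\]
By Lemma \ref{lem:zero} and \eqref{eq:genus} we get $|s(K_{\alpha,\beta})-s(A_{\beta-2\gamma})|\leq2$. Using both values of $\gamma$,
\[
s(A_{\beta+2})-2\leq s(K_{\alpha,\beta})\leq s(A_{\beta-2})+2.
\]
Both bounds are equal to $s(A_\beta)$ by \eqref{eq:linear}.
\end{proof}

\section{Consequences and remarks on calculations}\label{sec:consequences}

\begin{corollary}\label{cor:slice}
For all $N,m\geq1$ there are knots $K_0,\ldots,K_m$ such that
\begin{enumerate}
\item $K_0$ is slice, and $s^\F(K_j)=2j$ for every $j$ and every field $\F$;
\item the complexes $\cx{K_j}$ are all homotopy equivalent modulo $H^N$.
\end{enumerate}
In particular, the $K_j$ have the same reduced and unreduced Khovanov cohomology with any coefficients, and the first $N$ pages of their Bar-Natan spectral sequences agree over any field.
\end{corollary}

\begin{proof}
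Take $K$ and $K'$ from Theorem \ref{thm:main}. Let $K_j$ be the connected sum of $j$ copies of $K'$, of $m-j$ copies of $K$, and of $m$ copies of the concordance inverse $-K$. Then (1) follows from the additivity of $s$. As connected sum is composition of $1$-tangles, the equivalence $\cx{K}\simeq\cx{K'}$ modulo $H^N$ gives (2).

For the last statement we number the pages so that $E_1$ is Khovanov cohomology. If $C$ is the Bar-Natan complex, then $E_r$ is the image of the endomorphism of the cohomology of $C/H^rC$ given by multiplication with $H^{r-1}$, up to a shift. So $E_r$ depends only on $C$ modulo $H^r$.
\end{proof}

\subsection{Reading off the $s$-invariant}
By Corollary \ref{cor:slice}, no rule can recover $s^\F(K)$ from the Khovanov cohomology of $K$ for all knots, not even up to a bounded error. It does not help to use integer coefficients, or to combine the reduced and unreduced theories. The same is true for the Lipshitz--Sarkar refinements, as they differ from an $s$-invariant by at most $2$, see \cite[Lm.4.2]{LS}.

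The scanning algorithm in \cite{Sch} saves work by discarding objects far from homological degree $0$. One might also try to discard all terms divisible by a fixed power of $H$. Theorem \ref{thm:main} shows that the resulting complex does not determine $s$, however large the power is.

\begin{remark}
If a knot satisfies the Knight Move Conjecture, substituting $t=-q^{-4}$ in its rational Poincar\'e polynomial gives $q^{s}(q+q^{-1})$. So at most one of the knots $K_j$ in Corollary \ref{cor:slice} satisfies the conjecture.
\end{remark}

\subsection{Open questions}
Our knots are far too large for computer calculations. Already for $N=2$ the string link $X$ has $53$ strands. We have made no attempt to minimize this, and the smallest crossing number of a pair as in Theorem \ref{thm:main} is unknown.

The homotopy equivalence in Theorem \ref{thm:main} is defined over $\Z$, so it commutes with $\Sq^1$. We do not know whether the knots can be chosen to have the same Khovanov stable homotopy type, or even the same operation $\Sq^2$. The obstruction argument based on \eqref{eq:vanish} does not apply to spectra as it stands.

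\end{document}
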